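\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{sbthm}[subsubsection]{Theorem}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sbcor}[subsubsection]{Corollary}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}
\newtheorem{sbpara}[subsubsection]{}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
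\newcommand{\Image}{\operatorname{Im}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\DLM}{\ensuremath{(\mathrm D_{\mathrm{LM}})}}
\newcommand{\Dlog}{\ensuremath{(\mathrm D_{\log})}}
\newcommand{\Dz}{\ensuremath{(\mathrm D_0)}}
\newcommand{\Dcl}{\ensuremath{(\mathrm D)}}
\newcommand{\AV}[1]{\ensuremath{(\mathrm{AV}_{#1})}}

\begin{document}

\title{Log motives and the motivic $t$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Ito, Kato, Nakayama and Usui conjectured that numerical and homological equivalence agree for log motives. We prove that in characteristic $p$ their conjecture implies the existence of the motivic $t$-structure, and the conjectures of Parshin and Beilinson over finite fields. Conversely, it follows from the motivic $t$-structure and the standard conjectures. In every characteristic it implies the weak Lefschetz theorem for rational motivic cohomology.
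\end{abstract}

\noindent{\bf Contents}

\smallskip
\S\ref{intro}. Introduction

\S\ref{prep}. Preparations

\S\ref{van}. Affine vanishing

\S\ref{tstr}. The motivic $t$-structure

\S\ref{conv}. The converse

\S\ref{ex}. Examples in characteristic zero

\section{Introduction}\label{intro}

\begin{para}
Let $k$ be an algebraically closed field and $s$ the standard log point over $k$. Ito, Kato, Nakayama and Usui \cite{IKNU} constructed a category $\LM(s)$ of log motives. They conjectured that numerical and homological equivalence agree in it, and showed that this holds exactly when their log mixed motives form a Tannakian category. They left open how their theory is related to Voevodsky's.

Let $\cD_k$ be Voevodsky's category of geometric motives with $\Q$-coefficients. A bounded $t$-structure is called \emph{motivic} if the $\ell$-adic realization is $t$-exact and conservative. We compare two statements.

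\medskip
(i) Numerical and homological equivalence agree in $\LM(s)$.

(ii) $\cD_k$ has a motivic $t$-structure, and numerical and homological equivalence agree on smooth projective varieties over $k$.

\medskip\noindent
{\bf Theorem (= Theorem \ref{main} and Corollary \ref{convp}).} \emph{Let $k$ have characteristic $p>0$.}

(1) \emph{Statement {\rm(i)} implies {\rm(ii)}.}

(2) \emph{Statement {\rm(i)} implies the conjectures of Parshin and Beilinson: if $X$ is smooth and projective over a finite field of characteristic $p$, then $K_j(X)_\Q=0$ for $j>0$, and rational and numerical equivalence agree for $\Q$-cycles on $X$.}

(3) \emph{If the Hodge standard conjecture holds over $k$, then {\rm(ii)} implies {\rm(i)}.}

\medskip
Statement (i) concerns only cohomology classes. The theorem says that it nevertheless controls rational equivalence and the higher $K$-groups.
\end{para}

\begin{para}
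Beilinson \cite{Be} proved that in characteristic $0$ the motivic $t$-structure implies the standard conjectures. In the other direction, Hanamura \cite{Ha} obtained the $t$-structure from the standard conjectures together with Murre's conjectures and a vanishing conjecture of Beilinson--Soul\'e type. By (1), in characteristic $p$ the single conjecture (i) can replace all of these. Over finite fields, Geisser \cite{Ge} deduced Parshin's conjecture from those of Tate and Beilinson, and Kahn \cite{Ka} deduced Beilinson's from Tate's and finite-dimensionality. We assume neither the Tate conjecture nor finite-dimensionality.

The idea that log pure objects govern mixed objects is due to Kato, Nakayama and Usui \cite{KNU1}; see also their log Tate conjecture \cite{KNU2}.

Section \ref{prep} fixes notation and the hypotheses. The geometric construction is in Section \ref{van}. Parts (1) and (2) are proved in Section \ref{tstr}, and part (3) in Section \ref{conv}.
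\end{para}

\begin{para}
The result of Section \ref{van} holds in every characteristic.

\medskip\noindent
{\bf Theorem (cf.\ Theorem \ref{AV}).} \emph{Assume {\rm(i)}. Let $V$ be smooth and projective of dimension $n$, and let $D$ be a simple normal crossing divisor which is the support of an ample divisor. Then the map from motivic cohomology}
$$H^i(V,D;\Q(r))\to H^i_c(V\smallsetminus D,\Q_\ell(r))$$
\emph{is injective for $i\le\min(n,2r+1)$.}

\medskip
The main case asserts that a motivic class $a$ on $D$ extends to $V$ as soon as its cohomology class does. We construct a conic bundle $W\to D$ with a class that equals $a$ on one section and $0$ on another, and attach a copy of $V$ along each section. This class extends to $V\cup W\cup V$ in $\ell$-adic cohomology. A cycle in one singular fibre of $W$ distinguishes the extension from all motivic classes, unless $a$ extends to $V$. Since the fibres of $W$ are rational curves, the error terms have smaller Tate twist and vanish by induction. Finally we modify $V\cup W\cup V$ into a projective log smooth variety, to which (i) applies.

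That the gluing of classes on a singular variety detects rational equivalence goes back to Bloch \cite[Appendix A]{J1}. Singular hypersurfaces were used to carry a given cycle by Thomas \cite{Th}. The difficulty here is to stay within projective log smooth varieties.
\end{para}

\begin{para}
In characteristic $0$ our result is incomplete. There $K_0$ and homotopy $K$-theory of singular schemes differ, and we also use the form \Dlog\ of (i) defined by motivic cohomology (\ref{hyp}). The motivic $t$-structure implies \Dlog\ (Theorem \ref{converse}). From (i) or \Dlog\ we obtain the $t$-structure only on the subcategory generated by curves, abelian varieties and smooth hypersurfaces (Section \ref{ex}).
\end{para}

\section{Preparations}\label{prep}

Throughout, $k$ is algebraically closed of characteristic $p\ge0$, and $\ell\neq p$ is a prime. ``Prime to $p$'' is no condition if $p=0$. Numbers cited from \cite{IKNU} refer to its arXiv version of 2017.

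\subsection{Motivic cohomology}

\begin{sbpara}\label{facts}
We use motivic sheaves with $\Q$-coefficients, their six operations and their $\ell$-adic realization (\cite{Ay}, \cite{CD}). Put
$$H^i(S,\cF)=\Hom(\Q,\cF[i]),\quad H^i(S,r)=H^i(S,\Q(r)),\quad A^r(S)=H^{2r}(S,r).$$
For $S'\subset S$ closed, $H^i(S,S';r)$ is the relative group. The objects of $\cD_k$ which compute these groups are written $h(S)$ and $h(S,S')$. The \emph{cohomology} of an object of $\cD_k$ means that of its $\ell$-adic realization.

These groups ignore nilpotents, satisfy Mayer--Vietoris for closed covers, and vanish for $r<0$. If $S$ is smooth, then $A^r(S)=\CH^r(S)_\Q$ and $H^i(S,r)=0$ for $i>2r$. The Chern character identifies $KH_0(S)_\Q$ with $\bigoplus_rA^r(S)$ (\cite{Ci}, \cite{CD}). If $p>0$, then $K_0(S)_\Q=KH_0(S)_\Q$ (\cite{We}).
\end{sbpara}

\begin{sbpara}\label{corr}
Let $M$ be smooth of dimension $m$. Let $\pi\colon S\to M$ and $\nu\colon S'\to M$ be proper, with $S'$ smooth of dimension $m-c$. Proper base change and purity give
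$$\Hom(\pi_*\Q,\nu_*\Q(-c)[-2c])=\CH_m(S\times_MS')_\Q.$$
Composition with the Gysin map $\nu_*\Q(-c)[-2c]\to\Q$ is the pushforward to $\CH_m(S)_\Q$.
\end{sbpara}

\subsection{Forms of the conjecture}

\begin{sbpara}\label{hyp}
A \emph{semistable variety} means a projective strictly semistable log scheme $X$ over $s$, of some pure dimension $n$. Consider the following statements.

\medskip
\DLM\ Numerical and homological equivalence agree in $\LM(s)$ (\cite[Conjecture 3.3.5]{IKNU}).

\Dlog\ Let $X$ be semistable and $a\in A^r(X)$. If $\deg(ab)=0$ for all $b\in A^{n-r}(X)$, then the class of $a$ in log \'etale cohomology is zero.

\Dz\ Let $X$ be semistable and $Z$ an $r$-dimensional $\Q$-cycle on $X$ supported in the smooth locus. If $\langle a,Z\rangle=0$ for all $a\in A^r(X)$, then $\langle\alpha,Z\rangle=0$ for all $\alpha\in H^{2r}_{\text{\'et}}(X,\Q_\ell(r))$.

\Dcl\ Numerical and homological equivalence agree on smooth projective varieties over $k$.
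\end{sbpara}

\begin{sbprop}\label{forms}
$(1)$ Each of \DLM\ and \Dlog\ implies \Dz, and \Dz\ implies \Dcl.

$(2)$ If $p>0$, then \Dlog\ implies \DLM.
\end{sbprop}

\begin{proof}
(1) A cycle $Z$ in the smooth locus has a class with supports, and hence a class in $\gr^{n-r}K_0(X)_\Q$ and in $A^{n-r}(X)$. Suppose $\langle\alpha,Z\rangle\ne0$. Then the class of $Z$ in log \'etale cohomology is nonzero, because a smooth point has trace $1$ there. So \Dlog\ gives $a$ with $\langle a,Z\rangle\neq0$. The statement \DLM\ gives such an element of $\gr^rK_{\lim}(X)_\Q$, which by \cite[2.4.10]{IKNU} can be taken in $\gr^rK_0(X)_\Q$. For the last implication, take $X$ smooth.

(2) A nonzero morphism of $\LM(s)$ is given by some $a\in\gr^rK_0(X)_\Q$ with nonzero log class, where $X$ is projective, vertical and log smooth with free monoids. By \cite[2.1.13]{IKNU}, a base change $t=\tau^N$ and a log blow-up give a semistable $X'\to X$. Choose $b\in A^{n-r}(X')$ with $\deg(ab)\neq0$.

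The same base change and blow-up over $k[\tau]/(\tau^N)$ give a thickening $X''$ of $X'$. The morphism $X''\to X$ is projective and a local complete intersection: locally it is the fibre at $t=0$ of a morphism of smooth varieties flat over $\A^1_t$. Since $p>0$, the class $b$ comes from $\gr^{n-r}K_0(X'')_\Q$. Its pushforward to $X$ has intersection number $N\deg(ab)$ with $a$. By \cite[2.4.9]{IKNU}, the given morphism is not numerically trivial.
\end{proof}

\subsection{Affine pairs}

\begin{sbpara}
An \emph{affine pair} $(V,D)$ of dimension $n$ consists of a smooth projective $V$ of pure dimension $n$ and a simple normal crossing divisor $D=\bigcup_{j\in J}D_j$ which is the support of an effective ample divisor. If $n=0$, then $D$ is empty. Put $D_I=\bigcap_{j\in I}D_j$. A product of affine pairs is an affine pair. Consider the statement

\medskip
\AV{r}\ For every affine pair of dimension $n$ and every $i\le\min(n,2r+1)$, the map $H^i(V,D;r)\to H^i_c(V\smallsetminus D,\Q_\ell(r))$ is injective.

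\medskip\noindent
The target is zero for $i<n$, by Artin's vanishing theorem.
\end{sbpara}

\begin{sblem}\label{easy}
$(1)$ \AV{r} follows from its case $i=2r+1$.

$(2)$ Assume \AV{r}. If $A$ is a smooth ample divisor on a smooth projective $S$, then $H^i(S,A;r)=0$ for all $i<\dim S$.

$(3)$ \AV{r} is true for $r\le1$.
\end{sblem}

\begin{proof}
(1) We have $h(\bP^1,\{0,\infty\})=\Q[-1]\oplus\Q(-1)[-2]$. So a product with this pair raises $i$ and $n$ by one and keeps $r$.

(2) For $i>2r+1$ the group vanishes because $S$ and $A$ are smooth.

(3) Let $D^{[q]}$ be the disjoint union of the $q$-fold intersections, with $D^{[0]}=V$. The weight spectral sequence degenerates at $E_2$. Hence the complex $H^b(D^{[\bullet]},\Q_\ell)$ is exact in degrees $q<n-b$. For $r=0$, the motivic groups are the cohomology of $H^0(D^{[\bullet]},\Q)$, which injects into the weight $0$ part.

For $r=1$, the contributions to degree $i$ are $H^{i-1}$ of $H^0(D^{[\bullet]},\Q)\otimes k^\times$, and $H^{i-2}$ of $\mathrm{Pic}^0(D^{[\bullet]})_\Q$ and of $\mathrm{NS}(D^{[\bullet]})_\Q$. The first two vanish for $i\le n$, by the exactness for $b=0,1$. The third injects into the weight $2$ part, because the classes orthogonal to all curves form a functorial complement to $\mathrm{NS}\otimes\Q_\ell$ in $H^2$.
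\end{proof}

\begin{sblem}\label{bundle}
Let $(V,D)$ be an affine pair and $a\in A^r(D)$. There are an affine pair $(V',D')$ and a finite flat surjection $g\colon V'\to V$, with $g^{-1}(D)=D'$, such that $g^*a$ lies in the image of $\mathrm{ch}\colon K_0(D')_\Q\to\bigoplus_jA^j(D')$.
\end{sblem}

\begin{proof}
If $p>0$, take $V'=V$. Let $p=0$. Kawamata's covering lemma (\cite[4.1.12]{La}) gives an infinite tower of affine pairs over $(V,D)$, each step ramified with index $2$ along the whole boundary. Let $\hat D_j$ be the limit of the reduced preimages of $D_j$. By continuity it suffices to show that $K=KH$ on $\bigcup_j\hat D_j$.

On $\hat D_1\cup\dots\cup\hat D_j$, the ideal of $\hat D_j$ is idempotent. It is also flat, since each stalk is the colimit of $\cO\to\cO\to\cdots$, where the maps are the successive roots of an equation of $D_j$. So the Milnor square which separates $\hat D_j$ from the other components satisfies excision in $K$-theory (Suslin; see \cite{Ta}). The same holds inside each $\hat D_I$. Each $\hat D_I$ is a limit of regular schemes, so $K=KH$ on it. Now use induction on the number of components.
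\end{proof}

\section{Affine vanishing}\label{van}

\subsection{The statement and first reductions}

\begin{sbthm}\label{AV}
\Dz\ implies \AV{r} for all $r$.
\end{sbthm}

\begin{sbcor}
Assume \Dz. Let $A$ be a smooth ample divisor on a smooth projective $S$. Then $H^i(S,r)\to H^i(A,r)$ is bijective for $i<\dim A$ and injective for $i=\dim A$.
\end{sbcor}

The corollary follows by Lemma \ref{easy} (2). For $i=2r$ it is Hartshorne's conjecture \cite{Hs} with $\Q$-coefficients.

\begin{sbpara}
The rest of this section proves the theorem. Suppose that \AV{r} fails, with $r$ minimal. We shall construct a counterexample to \Dz.

By Lemma \ref{easy}, we have $r\ge2$, and there are a connected affine pair $(V,D)$ of dimension $n\ge2r+1$ and a nonzero $\xi\in H^{2r+1}(V,D;r)$ whose $\ell$-adic class is zero. As $H^{2r+1}(V,r)=0$, the class $\xi$ is the boundary of some $a\in A^r(D)$. Pullback by a finite flat cover is injective on these relative groups. So by Lemma \ref{bundle}, after rescaling, we may assume $a=\mathrm{ch}(\kappa)$ with $\kappa\in K_0(D)$.
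\end{sbpara}

\begin{sbpara}\label{setup}
Choose a very ample divisor with support $D$ and coefficients prime to $p$. Let $\cO(1)$ be its line bundle. Write $\kappa=[\cF]-[\cO(-b)^{\oplus b'}]$ with $\cF$ a vector bundle. Since $r\geq 2$, we have $\mathrm{ch}(\det\kappa)=1$. Twist $\cF\oplus(\det\kappa)^{-1}$ by a high power of $\cO(1)$, and add suitable line bundles $\cO(c)$. We obtain a vector bundle $\cE$ on $D$, of rank $e\ge r$, such that
\begin{itemize}
\item $\cE(-2)$ is globally generated;
\item $\det\cE\cong\cL^2|_D$, where $\cL=\cO(d)$ with $d>0$ prime to $p$;
\item up to degree $r$, $\mathrm{ch}(\cE)$ is $a$ plus a polynomial in $c_1(\cL)$.
\end{itemize}
Let $\zeta$ be the tautological class on $\bP(\cE)$, and let $s_j\in A^j(D)$ be the pushforward of $\zeta^{e-1+j}$. Then $s_r$ is $(r-1)!\,a$ plus a multiple of $c_1(\cL)^r$. After rescaling, $\xi$ is the boundary of $s_r$.

Let $x_j$ be the equation of $D_j$. The bundle $\cL$ has a section $x=\prod_jx_j^{b_j}$, with all $b_j$ positive and prime to $p$. Let $G$ be a general section of $\cL$ on $V$, and $B$ its divisor. A superscript $\circ$ indicates that the preimage of $B$ is removed. Thus
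$$s_j=0\ \text{ on }D^\circ\quad\text{for }0<j<r.$$
\end{sbpara}

\begin{sbpara}\label{J}
Let $\cJ$ be the restriction to $D$ of the direct image of $\Q$ from $V\smallsetminus D$. We write $\cJ$ also for its pullbacks. By purity and Mayer--Vietoris, $\cJ$ is a successive extension of the sheaves
$$\Q_{D_I}[1-|I|]\quad\text{and}\quad\Q_{D_I}(-|I|)[-|I|]\qquad(I\ne\emptyset),$$
where those of the first kind make up $\Q_D$. As $D^\circ$ is connected, $H^{2j}(D^\circ,\cJ(j))$ is $\Q$ for $j=0$, and it is zero for $j<0$.
\end{sbpara}

\begin{sblem}\label{nonext}
The image of $s_r$ in $H^{2r}(D^\circ,\cJ(r))$ does not come from $A^r(V^\circ)$.
\end{sblem}

\begin{proof}
The boundary map $H^{2r}(D^\circ,\cJ(r))\to H^{2r+1}(V^\circ,D^\circ;r)$ kills $A^r(V^\circ)$ and sends $s_r$ to the restriction of $\xi$. This restriction is nonzero by the Gysin sequence, since $H^{2r-1}(B,B\cap D;r-1)=0$ by \AV{r-1}.
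\end{proof}

\subsection{A conic bundle}

\begin{sbpara}
Choose general sections $y_1,\dots,y_{n-1}$ of $\cO(1)$ on $D$. Their common zeros form a nonempty reduced finite set $\Lambda$ in the smooth locus of $D^\circ$. Fix $o\in\Lambda$. For $i\le r$, put $\varphi_i=\sum_my_m\psi_{im}$, with general sections $\psi_{im}$ of $\cE(-1)$. For $r<i\le e$, let $\varphi_i$ be a general section of $\cE$. Put
$$\delta=\varphi_1\wedge\dots\wedge\varphi_e\in\Gamma(D,\cL^2).$$
Regard the $\varphi_i$ as sections of the tautological line bundle of $P_0=\bP(\cE)$, and let $P_l=\{\varphi_e=\dots=\varphi_{e-l+1}=0\}$. Write $\Delta=P_e$, and let $\nu\colon\Delta\to D$ be the projection. Its image is $\{\delta=0\}$, and $\nu^{-1}(o)=\bP^{r-1}$.
\end{sbpara}

\begin{sblem}\label{bertini}
Over each $D_I$ and each $D_I\cap B$, the scheme $P_l$ is smooth of codimension $l$ in $P_0$.
\end{sblem}

\begin{proof}
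Bertini's theorem applies except for $l>e-r$ along the spaces $\bP^{r-1}$ over $\Lambda$. There the derivative of $(\varphi_1,\dots,\varphi_r)$ along $D$ is a general $r\times(n-1)$ matrix of linear forms on $\bP^{r-1}$. Matrices of rank $<r$ have codimension $n-r>r-1$, so the rank is $r$ everywhere.
\end{proof}

\begin{sbpara}\label{univ}
All these data are pulled back from a smooth variety $M$. Indeed, $\cE$ and $\cO(1)$ come from the product of a Grassmannian and a projective space. Let $M$ be the bundle over this product which parametrizes an isomorphism $\det\cE\cong\cL^2$ and arbitrary vectors $y_m$, $\psi_{im}$ and $\varphi_i$ ($i>r$). Our choices define a morphism $D\to M$. We mark the universal objects with a subscript $M$. By Lemma \ref{bertini}, we may shrink $M$ around the image of $D$ so that $\Delta_M$ is smooth of dimension $\dim M-1$.

Let $\overline W_M\to M$ be the conic bundle
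$$uv=\delta z^2,$$
where the homogeneous coordinates $u,v,z$ take values in $\cL,\cL,\cO$. It is smooth over $M$ outside $\{u=v=0\}$. It has disjoint sections $\sigma_0=(1:0:0)$ and $\sigma_\infty=(0:1:0)$, both with normal bundle $\cL^{-1}$.
\end{sbpara}

\begin{sbpara}\label{trans}
Let $V^\natural\to V$ be the $\Gm^J$-torsor which trivializes all the $\cO(D_j)$, and put $S^\natural=S\times_VV^\natural$. The map $((x_j),G)\colon V^\natural\to\A^J\times\A^1$ is smooth along $D^\natural$. On $B$ this holds by Bertini's theorem, and off $B$ it holds because the weights $b_j$ of $G$ are prime to $p$.

We call a scheme $S$ over $D$ \emph{transversal} if $S^\natural\to\{\prod_jx_j=0\}\times\A^1$ is smooth.
\end{sbpara}

\begin{sbprop}\label{res}
There is a projective resolution $W_M\to\overline W_M$, which is an isomorphism outside $\{u=v=0\}$, such that $W=W_M\times_MD$ is transversal.
\end{sbprop}

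\begin{proof}
Work in the affine part $uv=\delta$. Suppose that $\delta$ vanishes to order at least $2$ along a smooth subvariety $Z$ of the base. Blow up the copy of $Z$ in $\{u=v=0\}$. The $u$-chart and the $v$-chart are smooth over $Z$ in local coordinates. The other charts form the hypersurface $u'v'=\delta/\varepsilon^2$ over the blow-up of the base along $Z$, where $\varepsilon$ is the exceptional equation. So it suffices to reach a smooth divisor by such replacements of $\delta$.

First blow up $\Lambda_M=\{y_1=\dots=y_{n-1}=0\}$. Then $\delta$ is replaced by $\varepsilon^{r-2}\det\varphi'$, where $\varphi'$ is $\varphi$ with its first $r$ columns divided by $\varepsilon$. The function $\varepsilon$ and the entries of $\varphi'$ are part of a coordinate system.

Next blow up the strict transforms of the loci where $\varphi'$ has corank at least $c$, for $c=e,\dots,2$, as for complete collineations \cite{Va}. Locally each step is the blow-up of the origin in the space of $c\times c$ matrices. It turns the determinant into the $c$-th power of the exceptional equation times a generic determinant of size $c-1$. So $\delta$ becomes a monomial in a simple normal crossing divisor.

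Finally use as centres the components with exponent at least $2$, and then the intersections of two components with exponent $1$. This ends with a smooth divisor.

It remains to compare with $D$. On each $D_I$ and each $D_I\cap B$, the systems from which the $\varphi_i$ were chosen generate $1$-jets away from $\Lambda$. So, in any characteristic, $\varphi$ is transversal there to the stratification by rank. On an exceptional divisor $\bP^{n-2}$ over $\Lambda$, the matrix $\varphi'$ reduces to a general $r\times r$ matrix of linear forms, which is transversal for the same reason. Hence $\varepsilon$ and the entries of the $c\times c$ block at a point of corank $c$ are part of a coordinate system relative to $\{\prod x_j=0\}\times\A^1$. Each centre therefore pulls back to a transversal scheme of the same codimension. The blow-ups commute with base change to $D$, and the above charts are transversal.
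\end{proof}

Write $\pi\colon W\to D$ for the projection, and put $C=W\smallsetminus(\sigma_0\cup\sigma_\infty)$.

\subsection{Classes on the conic bundle}

\begin{sblem}\label{WL}
The map $H^i(P_0^\circ,\cJ(r-1))\to H^i(\Delta^\circ,\cJ(r-1))$ is surjective for $i=2r-2$ and injective for $i=2r-1$.
\end{sblem}

\begin{proof}
It suffices to prove $H^{2r-1}(P_l^\circ,P_{l+1}^\circ;\cJ(r-1))=0$ for $l<e$. Let $S\supset A$ be the parts of $P_l\supset P_{l+1}$ over $D_I$. Then $A$ is a smooth ample divisor on $S$, and $\dim S\ge n-|I|$. By \ref{J}, we must show that $H^i(S^\circ,A^\circ;r')=0$ for $i\le2r-|I|$ and $r'<r$. In the Gysin sequence this group lies between $H^i(S,A;r')$ and $H^{i-1}(S\cap B,A\cap B;r'-1)$. Since $i<\dim S$, both vanish by Lemma \ref{easy} (2).
\end{proof}

The fibre of $\cJ$ at $o$ is $\Q\oplus\Q(-1)[-1]$. Fix a retraction onto $\Q$. Through it, a class $w\in H^{2r}(C^\circ,\cJ(r))$ can be paired with a proper $r$-cycle in the fibre $C_o$.

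\begin{sbprop}\label{key}
There is a proper $r$-cycle $\Sigma$ in $C_o$ with the following property. Every $w\in H^{2r}(C^\circ,\cJ(r))$ extends to $W^\circ$, and every extension satisfies
$$\sigma_0^*w-\sigma_\infty^*w=\langle w,\Sigma\rangle\,s_r\quad\text{in }H^{2r}(D^\circ,\cJ(r)).$$
\end{sbprop}

\begin{proof}
The divisor of $u/v$ on $W_M$ is $2\sigma_\infty-2\sigma_0$ plus a divisor lying over $\{\delta=0\}$. The proper map $\Delta_M\to\{\delta=0\}$ is surjective. So the class of $\sigma_0-\sigma_\infty$ is the pushforward of a $\Q$-cycle on $W_M\times_M\Delta_M$. Apply \ref{corr} and pull back to $D$. We get a morphism
$$\Gamma\colon\pi_*\Q\to\nu_*\Q(-1)[-2]\quad\text{with}\quad\nu_!\circ\Gamma=\sigma_0^*-\sigma_\infty^*,$$
where $\nu_!$ is the Gysin map. Note that $\nu_!(\zeta^j)=s_{j+1}$. By the projection formula, $\Gamma$ and $\nu_!$ act on cohomology with coefficients in $\cJ$, and they commute with multiplication by classes from $D^\circ$.

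Restrict $\Gamma$ to $o$ and integrate over $\nu^{-1}(o)=\bP^{r-1}$. This gives a morphism $h(W_o)\to\Q(-r)[-2r]$, that is, the class of an $r$-cycle $\Sigma$ on $W_o$. Near the two sections $W_o$ is a curve, and $r\ge2$. So $\Sigma$ lies in $C_o$.

We show that $w$ extends. Its residues $\rho_0,\rho_\infty\in H^{2r-1}(D^\circ,\cJ(r-1))$ satisfy $[\sigma_0]\,\pi^*\rho_0+[\sigma_\infty]\,\pi^*\rho_\infty=0$. Pushing forward by $\pi$ gives $\rho_\infty=-\rho_0$. Applying $\Gamma$ then gives $\lambda\,\nu^*\rho_0=0$, where $\lambda=\Gamma([\sigma_0]-[\sigma_\infty])\in A^0(\Delta)$. The scheme $\Delta$ is connected, since over each $D_j$ and each component of $D_i\cap D_j$ it is a complete intersection of positive dimension. So $\lambda$ is a constant. It is nonzero because
$$\nu_!\lambda=(\sigma_0^*-\sigma_\infty^*)([\sigma_0]-[\sigma_\infty])=-2c_1(\cL).$$
Hence $\nu^*\rho_0=0$, and $\rho_0=0$ by Lemma \ref{WL}.

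Now let $w$ denote an extension. By Lemma \ref{WL}, the projective bundle formula and \ref{J},
$$\Gamma(w)=\sum_{j=0}^{r-1}w_j\zeta^j,\qquad w_j\in H^{2(r-1-j)}(D^\circ,\cJ(r-1-j)),\quad w_{r-1}\in\Q.$$
Restriction to $\nu^{-1}(o)$ shows that $w_{r-1}=\langle w,\Sigma\rangle$. By \ref{setup}, we have $\nu_!\Gamma(w)=\sum_jw_js_{j+1}=w_{r-1}s_r$.
\end{proof}

\begin{sblem}\label{alpha}
Let $T=V\cup W\cup V$ be obtained by identifying $D\subset V$ with $\sigma_0$ in the first copy of $V$, and with $\sigma_\infty$ in the second. There is $\alpha\in H^{2r}_{\text{\rm\'et}}(T,\Q_\ell(r))$ with $\langle\alpha,\Sigma\rangle=1$.
\end{sblem}

\begin{proof}
On $M$, the class $s_r=\nu_!\zeta^{r-1}$ is represented by a cycle in $\{\delta=0\}$. Pull this cycle back to the line bundle $\{u\neq0\}\subset W_M$ and take the closure. The result lies in $\{v=0\}$, so it misses $\sigma_\infty$. It defines $w\in A^r(W)$ with $\sigma_0^*w=s_r$ and $\sigma_\infty^*w=0$. Proposition \ref{key} and Lemma \ref{nonext} give $\langle w,\Sigma\rangle=1$.

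The $\ell$-adic class of $\xi$ is zero, so that of $s_r$ extends to $V$. By Mayer--Vietoris, the class of $w$ extends to $T$.
\end{proof}

\subsection{A semistable variety over $T$}

In general $T$ has no log smooth structure, because the normal bundles of the two sections are too negative. To correct this, we replace $D\subset V$ by the limit of a pencil in $|\cL|$.

\begin{sbpara}\label{Y}
Fix $N\ge\max_j b_j$ and put $t=\tau^N$. Choose a smooth toric variety $\cT$, projective and birational over $\A^J\times\A^1_\tau$, on which the ideal $(x,t)$ is invertible. Give $\cT$ the log structure of the divisor $\tau=0$. It is log smooth over $\A^1_\tau$, because $\tau$ is a primitive character of the torus.

The scheme $V^\natural\times_{\A^J}\cT$ descends to a projective modification $\cV\to V\times\A^1_\tau$, which is vertical and log smooth over $\A^1_\tau$. A subscript $0$ on such a family denotes its fibre at $\tau=0$.

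Let $\cT'\subset\cT$ be the open set where $x/t$ is regular. On the corresponding part of $\cV$, put $\eta=x/t-G$, a section of $\cL$. Its zero locus is closed in $\cV$. Let $Y=\{\eta=\tau=0\}$. By \ref{trans}, $\eta$ is a coordinate of $\cV^\natural$ relative to $\cT'$ near $Y^\natural$.

On $\cT'$, the function $\tau^N$ divides $(\prod x_j)^N$, so $\tau$ divides $\prod x_j$. Hence $((x_j),x/t)$ maps $\cT'_0$ to $\{\prod x_j=0\}\times\A^1$, and $Y^\natural$ is the pullback of $D^\natural$ under this map. In particular $Y$ maps to the reduced scheme $D$. For every transversal $S$, the scheme $(S\times_DY)^\natural$ is smooth over $\cT'_0$. Thus $S\times_DY$, with the log structure pulled back from $\cV$, is vertical and log smooth over $s$.
\end{sbpara}

\begin{sbpara}
Let $\cP$ be the blow-up of $\cV$ along $\{\eta=t=0\}$, and put $\mu=\eta/t$. Over the centre it has two charts. The chart $\eta=t\mu$ has special fibre the line bundle $\cL$ over $Y$, with coordinate $\mu$ and with log structure pulled back from $Y$. The other chart is the family of nodal curves $\eta\cdot\mu^{-1}=\tau^N$. So $\cP$ is vertical and log smooth over $\A^1_\tau$. Its fibre $\cP_0$ is the union of $\cV_0$ and a $\bP^1$-bundle over $Y$, meeting along $\mu=\infty$.

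The open sets $\{u\neq0\}$ and $\{v\neq0\}$ of $C\times_DY$ are both the $\Gm$-bundle of $\cL$ over $Y$. Glue a copy of $\cP_0\smallsetminus\{\mu=0\}$ to each of them, by $\mu=u$ and by $\mu=v$. This gluing along open sets gives a vertical log smooth scheme $X_1$ over $s$. Its underlying scheme is
$$\cV_0\ \cup_Y\ (W\times_DY)\ \cup_Y\ \cV_0,$$
so there is a morphism $X_1\to T$.

The scheme $X_1$ is projective. Indeed, $W\to D$ has a relatively ample divisor of the form $b(\sigma_0+\sigma_\infty)-E$ with $E$ exceptional. Its line bundle restricts to $\cL^{-b}$ on both sections. So it glues with $\cL^{-b}$ on the two copies of $\cV_0$, and the result is relatively ample for $X_1\to\cV_0$.
\end{sbpara}

\begin{sbpara}\label{X}
By semistable reduction (\cite[2.1.13]{IKNU}), a Kummer base change and a projective subdivision of the fan of $X_1$ give a semistable variety $X\to X_1$.

The fibres of $W\to D$ are connected. So the strata of $C\times_DY$ correspond bijectively to those of $Y$, and the part of $X$ over $C\times_DY$ is $C\times_D\tilde Y$ for some proper $\tilde Y\to Y$. Removing $\{\mu=0\}$ does not change the fan of $\cP$. So each of the other two open pieces of $X$ is $\tilde\cP_0\smallsetminus\{\mu=0\}$, where $\tilde\cP\to\cP$ is given by the same base change and subdivision. The two models $\tilde\cP$ agree over the chart $\eta=t\mu$.

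At a point of $Y$ over $o$, the function $x/t=G$ is a unit and only one $x_j$ vanishes. So the cone of such a point is a ray, and there are finitely many such points. The same is then true for $\tilde Y$. For $y\in\tilde Y$ over $o$, it follows that $C_o\times\{y\}$ lies in the smooth locus of $X$.
\end{sbpara}

\subsection{Proof of Theorem \ref{AV}}

\begin{sbpara}\label{B}
We need to transfer classes from $X$ to $V^\circ$ and $C^\circ$. Trivialize $\cL$ on $V^\circ$ by $G$. Let $\cB$ be the blow-up of $V^\circ\times\A^1_t$ along the ideal $(x-t,\,t^2)$. Let $\cB_0$ be its reduced fibre at $t=0$, and let $\cJ_\cB$ be the restriction to $\cB_0$ of the direct image of $\Q$ from $\{t\neq0\}$. We use two facts.

\medskip
(a) Proper base change for $\cB\to V^\circ\times\A^1$ gives
$$H^{2r}(\cB_0,\cJ_\cB(r))=A^r(V^\circ)\oplus H^{2r-1}(V^\circ,r-1)=A^r(V^\circ).$$

(b) The chart $\Omega=\{x=t+t^2\mu\}$ of $\cB$ is \'etale over $V^\circ\times\A^1_\mu$ along $t=0$, and $x/t$ is a unit there. Hence $\Omega\cap\cB_0=D^\circ\times\A^1$, and on this set $\cJ_\cB$ is the pullback of $\cJ$.
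\end{sbpara}

\begin{sbpara}
The ideal $(x-t,t^2)$ is invertible on $\cP^\circ$. So for each of the two models there is a proper generically finite map $q\colon\tilde\cP^\circ\to\cB$. Where $t\neq0$ both varieties are smooth, and the pushforward divided by the degree gives $q_*\Q\to\Q$. By adjunction and proper base change we get
$$\theta\colon q_*\Q_{\tilde\cP^\circ_0}\to\cJ_\cB,\qquad\theta(1)=1.$$
Over $D^\circ\times\A^1$, the map $q$ is the product of $q\colon\tilde Y^\circ\to D^\circ$ with $\A^1$, up to nilpotents. By (b) and homotopy invariance, $\theta$ is there the pullback of a unique morphism
$$\theta_0\colon q_*\Q_{\tilde Y^\circ}\to\cJ.$$
By \ref{X}, $\theta_0$ is the same for the two models.

Take the fibre of $\theta_0$ at $o$ and compose it with our retraction onto $\Q$. This gives rational numbers $c_y$, indexed by the points $y\in\tilde Y$ over $o$, with $\sum c_y=1$. Put
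$$Z=\sum_yc_y\,(\Sigma\times\{y\}).$$
This is an $r$-cycle in the smooth locus of $X$. The pullback to $X$ of the class $\alpha$ of Lemma \ref{alpha} satisfies $\langle\alpha,Z\rangle=1$.
\end{sbpara}

\begin{sbpara}
Let $a'\in A^r(X)$. We show that $\langle a',Z\rangle=0$.

Restrict $a'$ to $C^\circ\times_D\tilde Y$ and apply $\theta_0$. We get $w\in H^{2r}(C^\circ,\cJ(r))$ with $\langle w,\Sigma\rangle=\langle a',Z\rangle$. Extend $w$ to $W^\circ$ by Proposition \ref{key}. The open set $\{u\neq0\}$ of $W^\circ$ is a line bundle with zero section $\sigma_0$. So on $\{u\ne0\}\cap C^\circ=D^\circ\times\Gm$, the class $w$ is the pullback of $\sigma_0^*w$.

Next restrict $a'$ to the first copy of $\tilde\cP_0^\circ\smallsetminus\{\mu=0\}$ and apply $\theta$. We get a class on $\cB_0\smallsetminus\{\mu=0\}$ with coefficients in $\cJ_\cB(r)$. On $D^\circ\times\Gm$ it equals $w$, so it is pulled back from $D^\circ$. Hence it has no residue along $\mu=0$, and it extends to $\cB_0$. By \ref{B} (a), it comes from $A^r(V^\circ)$.

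Thus $\sigma_0^*w$ comes from $A^r(V^\circ)$. The same holds for $\sigma_\infty^*w$, and hence, by Proposition \ref{key}, for $\langle a',Z\rangle s_r$. Lemma \ref{nonext} now gives $\langle a',Z\rangle=0$.

So $(X,Z)$ violates \Dz. This proves Theorem \ref{AV}. \qed
\end{sbpara}

\section{The motivic $t$-structure}\label{tstr}

\subsection{Split motives}

In this subsection we assume \Dcl\ and \AV{r} for all $r$. By Jannsen's theorem \cite{J2}, homological motives then form a semisimple abelian category. We regard Chow motives as objects of $\cD_k$, and write $M\{j\}=M(-j)[-2j]$.

\begin{sbpara}
Let $\cC$ be a class of objects of $\cD_k$ with cohomology only in degree $0$, closed under sums, direct summands, duals and Tate twists. We call $\cC$ \emph{admissible} if, for all $M,M'\in\cC$,

\medskip
$(*)$\quad $\Hom(M,M'[j])=0$ for $j<0$, and $\Hom(M,M')$ acts faithfully on cohomology.

\medskip\noindent
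A Chow motive is \emph{$\cC$-split} if it has the form $\bigoplus_ih^i[-i]$ with $h^i\in\cC$.

Call an object $R$ with cohomology only in degree $0$ \emph{affine} if, for some affine pair $(V,D)$ of dimension $n$, the object $R[-n]$ is a Chow motive and a summand of $h(V,D)$. Let $\cC_{\rm aff}$ consist of the $M$ such that both $M$ and $M^\vee$ are summands of sums of Tate twists of affine objects.
\end{sbpara}

\begin{sblem}\label{aff}
The class $\cC_{\rm aff}$ is admissible and closed under $\otimes$. The motive of a smooth projective curve is $\cC_{\rm aff}$-split.
\end{sblem}

\begin{proof}
Tensor products of affine objects are affine. For $R$ affine, $\Hom(\Q,R(r)[j])$ is a summand of $H^{n+j}(V,D;r)$. It vanishes if $n+j>2r$, because $R[-n]$ is a Chow motive. In the remaining cases with $j\le0$, \AV{r} applies. For a connected curve $X$, the motive $h^1(X)$ is a summand of $h(X,\{\mathrm{pt}\})$ and is self-dual up to twist.
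\end{proof}

\begin{sblem}\label{split}
Let $\cC$ be admissible.

$(1)$ A morphism of $\cC$-split motives which is bijective on cohomology is an isomorphism. Summands of a $\cC$-split motive are $\cC$-split, and every summand of its homological motive lifts to such a summand.

$(2)$ The thick subcategory generated by any family of $\cC$-split motives has a motivic $t$-structure.
\end{sblem}

\begin{proof}
(1) By $(*)$, the endomorphism ring of $\bigoplus h^i[-i]$ is triangular, and its diagonal part acts faithfully on cohomology. So the homologically trivial endomorphisms form a nilpotent ideal, and every idempotent is conjugate to a diagonal one. Together with semisimplicity, this gives (1).

(2) Decompose each $h^i$ into summands $S$ such that $S[-i]$ is simple as a homological motive. A nonzero morphism $S\to S'$ is nonzero on cohomology. So $S$ and $S'$ have the same weight, and it is an isomorphism by (1).

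Consider a finite successive extension of shifts of such objects. Suppose that a step $S'[b]$ is followed by a quotient $S[a]$ with $a>b$. The connecting morphism $S[a]\to S'[b+1]$ is zero or an isomorphism, so the two steps can be exchanged or cancelled. Hence the steps can be sorted by degree, which gives truncation triangles. Orthogonality follows from $(*)$. We get a bounded $t$-structure whose heart consists of the successive extensions of the objects $S$, and it is motivic. A triangulated category with a bounded $t$-structure is idempotent complete, so this subcategory is thick.
\end{proof}

\begin{sblem}\label{lef}
Let $\cC$ be admissible. Let $X$ be smooth and projective of dimension $n\geq1$, and suppose that its smooth hyperplane sections have $\cC$-split motives. Then $h(X)=Q\oplus R[-n]$, where $Q$ is $\cC$-split, $R$ has cohomology only in degree $0$, and $R\cong R^\vee(-n)$.

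Moreover there is a morphism $Q'\to h(X)$ with the following properties for every smooth hyperplane section $A$. The composite $Q'\to h(A)$ is a split injection whose cokernel realizes the vanishing cohomology. The Gysin map $h(A)\{1\}\to h(X)\to R[-n]$ kills $Q'\{1\}$.
\end{sblem}

\begin{proof}
Let $L$ be the hyperplane class. By weak Lefschetz, semisimplicity and Lemma \ref{split} (1), for each $i<n$ there are a $\cC$-split motive $P^i$ and a morphism $P^i\to h(X)$ which identifies its cohomology with $H^i_{\rm prim}(X)$. Put
$$Q=\bigoplus_{i<n}\ \bigoplus_{0\le j\le n-i}P^i\{j\},\qquad Q'=\bigoplus_{i<n}\ \bigoplus_{0\le j<n-i}P^i\{j\},$$
and map both to $h(X)$ by the powers $L^j$. The composite
$$Q\to h(X)\cong h(X)^\vee\{n\}\to Q^\vee\{n\}$$
is bijective on cohomology by hard Lefschetz, so it is an isomorphism. Let $R[-n]$ be the orthogonal complement of $Q$. It is self-dual, and its cohomology is $H^n_{\rm prim}(X)$.

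The claim on $Q'\to h(A)$ follows from the Lefschetz theorems and Lemma \ref{split} (1). Restriction to $A$ followed by the Gysin map is $L$, which sends $Q'\{1\}$ into $Q$.
\end{proof}

\subsection{Main theorem}

\begin{sbthm}\label{main}
Let $p>0$, and assume \DLM, or only \Dz. Then \Dcl\ holds and $\cD_k$ has a motivic $t$-structure. Moreover, for every smooth projective $X$ over a finite field of characteristic $p$, we have $K_j(X)_\Q=0$ for $j>0$, and numerically trivial elements of $\CH^*(X)_\Q$ are zero.
\end{sbthm}

By Proposition \ref{forms} and Theorem \ref{AV}, \Dcl\ and all \AV{r} hold over $k$. They hold also over $k_0=\overline\F_p$, since extension of scalars is injective on motivic cohomology and preserves numerical triviality.

\begin{sbpara}\label{step1}
We first show that over $k_0$ every $h(X)$ is $\cC_{\rm aff}$-split. We use induction on $n=\dim X$, and may assume that $X$ is connected and $n\ge2$. It suffices to show that the object $R$ of Lemma \ref{lef} is affine.

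After a Veronese embedding of large degree, choose a sufficiently general Lefschetz pencil $(X_t)$. Choose $\F_q$ over which the pencil, the decomposition $h(X)=Q\oplus R[-n]$ and the morphism $Q'\to h(X)$ are defined. Let $F$ be the $q$-Frobenius.

Let $X_t$ be a smooth member, with $t\in\bP^1(\F_{q^d})$, and put $E_t=(h(X_t)/Q')\{1\}$. Let $\chi_t(T)\in\Q[T]$ be the determinant of $T^d-F^d$ on the cohomology of $E_t$. Deligne's gcd theorem (\cite[4.5.1]{De}; see also \cite{KM}) says that no number $\beta$ has $\beta^d$ as a Frobenius eigenvalue on the vanishing cohomology of $X_t$ for all such $(d,t)$. So the $\chi_t$ have no common root, and $1=\sum_tg_t\chi_t$ for finitely many $g_t\in\Q[T]$.

By induction $E_t$ is $\cC_{\rm aff}$-split, and its cohomology lies in a single degree. So $\chi_t(F)=0$ on $E_t$, by $(*)$. The Gysin map $h(X_t)\{1\}\to R[-n]$ factors through $E_t$ and commutes with $F^d$. By the Gysin triangle, the composite
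$$h(X)\to R[-n]\xrightarrow{\chi_t(F)}R[-n]$$
therefore factors through $h(X\smallsetminus X_t)$. Hence the identity of $R[-n]$ factors through $\bigoplus_th(X\smallsetminus X_t)$. By duality, $R[-n]$ is a summand of $\bigoplus_th(X,X_t)$, so $R$ is affine.

Chow motives generate $\cD_{k_0}$. By Lemma \ref{split} (2), it has a motivic $t$-structure.
\end{sbpara}

\begin{sbpara}
We pass to $k$. Let $M\in\cD_k$ have cohomology only in degree $0$. Spread it out to a dualizable motive $M_S$ on a smooth connected $f\colon S\to\operatorname{Spec}k_0$. Then $\Hom(\Q,M[j])$ is the colimit over such $S$ of $\Hom(\Q,f_*M_S[j])$.

The object $f_*M_S\in\cD_{k_0}$ has no cohomology in negative degrees, and its cohomology in degree $0$ injects into that of $M$. The realization is faithful on the heart of a motivic $t$-structure. So, by \ref{step1}, $\Hom(\Q,M[j])$ vanishes for $j<0$ and injects into cohomology for $j=0$.

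Thus the class $\cC$ of all objects of $\cD_k$ with cohomology only in degree $0$ is admissible. By Lemma \ref{lef} and induction on the dimension, all Chow motives over $k$ are $\cC$-split. Lemma \ref{split} (2) gives the motivic $t$-structure on $\cD_k$.
\end{sbpara}

\begin{sbpara}
Finally let $X$ be smooth and projective over $\F_q$. We use the Frobenius argument of \cite{Ge} and \cite{Ka}. The group $H^i(X,r)$ injects into
$$H^i(X_{k_0},r)=\bigoplus_w\Hom(\Q,h^w(r)[i-w]).$$
We may assume that the decomposition is defined over $\F_q$. The Frobenius acts on $H^i(X,r)$ by $q^r$. By $(*)$, it is annihilated on $h^w$ by its characteristic polynomial, whose roots have weight $w$. So only $w=2r$ contributes. By $(*)$ again, $H^i(X,r)=0$ for $i<2r$, and $\CH^r(X)_\Q$ injects into cohomology. With \Dcl, this completes the proof of Theorem \ref{main}. \qed
\end{sbpara}

\begin{sbcor}
For $k=\overline\F_p$, the statement \Dz\ is equivalent to the conjunction of the conjectures of Parshin and Beilinson in characteristic $p$.
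\end{sbcor}

\begin{proof}
Assume the two conjectures, and let $X=\bigcup X_j$ be semistable. By Parshin's conjecture, $A^r(X)$ is the kernel of $\bigoplus A^r(X_j)\to\bigoplus A^r(X_i\cap X_j)$. By Beilinson's conjecture, the intersection pairings on these strata are perfect. So a cycle orthogonal to $A^r(X)$ lies in the image of the transposed map, and its class in $\CH_r(X)_\Q$ is zero.
\end{proof}

\section{The converse}\label{conv}

In this section we assume the standard conjectures over $k$, that is, \Dcl\ and the Hodge standard conjecture. Tate twists are omitted.

\subsection{The strata of a semistable variety}

\begin{sbpara}
Let $X=\bigcup X_j$ be semistable of dimension $n$, with an ample class $L$. Let $C^q$ be the $\ell$-adic cohomology of the disjoint union of the $(q+1)$-fold intersections. Let $\rho\colon C^q\to C^{q+1}$ be the alternating sum of the restrictions, and let $\gamma\colon C^{q+1}\to C^q$ be its transpose.

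The log structure gives line bundles $\cO(X_j)$ on $X$, with sections vanishing on $X_j$, and their product is trivial. This gives the usual relation
$$\rho\gamma+\gamma\rho=0\quad\text{on }C^q\text{ for }q\ge1.$$
The next lemma is a form of results of Guill\'en--Navarro Aznar \cite{GN} and Bloch--Gillet--Soul\'e \cite{BGS}. We include a proof because $X$ need not be smoothable.
\end{sbpara}

\begin{sblem}\label{kahler}
$(1)$ For $q\ge1$, the group $H^q(C^\bullet,\rho)$ satisfies hard Lefschetz with centre $n-q$.

$(2)$ We have $\Ker(\rho|C^0)=\cH\oplus\gamma\rho\,C^0$, where $\cH$ is stable under the Lefschetz $\mathfrak{sl}_2$ and is the image of an algebraic projector.
\end{sblem}

\begin{proof}
Let $\Lambda$ now denote the dual Lefschetz operator, and let $\mathsf w$ be the Weyl element of $\mathrm{SL}_2$. Put the form $(-1)^{i(i+1)/2}\langle x,\mathsf wy\rangle$ on classes of degree $i$. By the standard conjectures, its adjoint $f\mapsto f^*$ is a positive involution on the finite-dimensional $\Q$-algebra of algebraic endomorphisms of $\bigoplus C^q$ (\cite[3.11]{Kl}). So the Hodge decompositions hold for
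$$\Box_\rho=\rho\rho^*+\rho^*\rho,\qquad\Box_\gamma=\gamma\gamma^*+\gamma^*\gamma.$$

Both $\rho$ and $\gamma$ commute with $L$ and have $\mathfrak{sl}_2$-weight $1$. The first preserves $i$, and the second raises it by $2$. Hence, for a fixed sign $\epsilon$,
$$\rho^*=\mathsf w^{-1}\gamma\mathsf w=\epsilon[\Lambda,\gamma],\qquad\gamma^*=-\mathsf w^{-1}\rho\mathsf w=-\epsilon[\Lambda,\rho].$$
It follows that
$$\Box_\rho-\Box_\gamma=\epsilon[\Lambda,\rho\gamma+\gamma\rho],\quad[L,\Box_\rho]=\epsilon(\rho\gamma+\gamma\rho),\quad\rho\gamma^*+\gamma^*\rho=0.$$
So on $C^q$ with $q\geq1$ the two Laplacians are a single operator $\Box$, which commutes with $L$. This proves (1).

Put $\cH=\Ker\rho\cap\Ker\gamma^*\subset C^0$. It is $\mathfrak{sl}_2$-stable, it is the image of an algebraic projector, and it meets $\Image\gamma$ in $0$. Let $x\in C^0$ with $\rho x=0$. Write $\gamma^*x=\Box y$ with $y\in\Image\Box\subset C^1$. Since $\rho$ and $\gamma^*$ kill $\gamma^*x$, they kill $y$. So $y=\rho z$ for some $z\in C^0$, and $\gamma^*x=\gamma^*\gamma\rho z$. As $\rho\gamma\rho=0$, we get $x-\gamma\rho z\in\cH$.
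\end{proof}

\subsection{From the $t$-structure to log motives}

\begin{sbthm}\label{converse}
If the standard conjectures hold over $k$ and $\cD_k$ has a motivic $t$-structure, then \Dlog\ holds.
\end{sbthm}

If $p=0$, the first hypothesis follows from the second (\cite{Be}).

\begin{proof}
Let $\mathsf H^b$ be the $b$-th cohomology object of $h(X)$. The realization is exact and faithful on the heart, so isomorphisms can be checked $\ell$-adically. The image of $\mathsf H^\bullet$ in $C^0$ is $\Ker\rho$. The kernel of this map has weights $<b$ in degree $b$, and its graded pieces are the $H^q(C^\bullet,\rho)$ with $q\ge1$.

Let $K\subset\mathsf H^\bullet$ be the preimage of $\cH$. By Lemma \ref{kahler}, $K$ satisfies hard Lefschetz with centre $n$.

The localized Chern class of $\cO(X_j)$ gives a morphism $h(X_j)\{1\}\to h(X)$. Let $S\subset\mathsf H^\bullet$ be the sum of the images. The composite to $C^0$ is $-\gamma\rho$, and $S^b$ is pure of weight $b$. So $S$ maps isomorphically onto $\gamma\rho\,C^0$, and $\mathsf H^\bullet=K\oplus S$ as $L$-modules.

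The image of $S$ in log \'etale cohomology is zero. Indeed, the class of $\cO(X_j)$ in $H^1_{X_j}(X,\cO^\times)$ is the boundary of a section of $M_X^{\rm gp}/\cO^\times$ supported on $X_j$. So it vanishes in $H^1_{X_j}(X,M_X^{\rm gp})$, and the log Kummer sequence applies.

\medskip
{\bf Claim.} The spectral sequence $\Hom(\Q,\mathsf H^b(*)[i])\Rightarrow H^{i+b}(X,*)$ degenerates at $E_2$.

\medskip
We argue page by page. For $X_j$ the spectral sequence degenerates (\cite[1.4]{Be}), and $S$ is a split quotient of the cohomology objects of the $h(X_j)\{1\}$. So the differentials vanish on $S$. The primitive part of $K^b$ is killed by $L^{n-b+1}$. For $b'<b$, this operator is a split injection on $\mathsf H^{b'}$, by hard Lefschetz for $K$ and for the $X_j$. So the differentials vanish on the primitive parts of $K$, and hence on $K$. This proves the claim.

Now let $a\in A^r(X)$ have nonzero log class. Then its component $a_K\in\Hom(\Q,K^{2r})$ is nonzero. By weights, its image $\eta\in\cH$ is nonzero, and $\eta$ is an algebraic class on $\coprod X_j$. By the claim, $\mathsf wa_K\in\Hom(\Q,K^{2n-2r})$ lifts to some $b\in A^{n-r}(X)$. Since $\Image\gamma$ is orthogonal to $\Ker\rho$, we have $\deg(ab)=\langle\eta,\mathsf w\eta\rangle$. This is nonzero by the Hodge standard conjecture.
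\end{proof}

With Proposition \ref{forms} (2) and Theorem \ref{main}, this gives

\begin{sbcor}\label{convp}
Let $p>0$, and assume the Hodge standard conjecture over $k$. Then \DLM\ holds if and only if \Dcl\ holds and $\cD_k$ has a motivic $t$-structure.
\end{sbcor}

\section{Examples in characteristic zero}\label{ex}

The argument of \ref{step1} uses the Frobenius, and we know no substitute for it when $p=0$. For some varieties it is not needed.

\subsection{Curves, abelian varieties and hypersurfaces}

\begin{sbthm}
Let $p=0$ and assume \Dz. The thick tensor subcategory of $\cD_k$ generated by the Tate twists of the motives of smooth projective curves, abelian varieties and smooth hypersurfaces has a motivic $t$-structure.
\end{sbthm}

\begin{proof}
By Lemmas \ref{aff} and \ref{split}, it suffices to show that these motives are $\cC_{\rm aff}$-split. Curves were treated in Lemma \ref{aff}. The motive of an abelian variety is a sum of summands of tensor powers of $h^1$ of a curve (\cite{Ku}).

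Let $X=\{f=0\}$ be a smooth hypersurface of degree $d\ge2$. As in Shioda--Katsura \cite{SK}, consider the smooth hypersurface $V=\{f+y^d+z^d=0\}$, and put $D=\{z=0\}$. The group $\mu_d$ acts on $z$ and fixes $D$ pointwise. So the non-invariant part of $h(V)$ is a summand of $h(V,D)$. It is self-dual up to twist and has cohomology only in the middle degree. The invariant part is the motive of a projective space. Thus $h(V)$ is $\cC_{\rm aff}$-split.

Choose two roots $\omega_1\ne\omega_2$ of $\omega^d=-1$. The sections $\{y=\omega_iz\}$ of $V$ are cones over $X$, and they meet transversally along $X$. Their resolutions are $\bP^1$-bundles over $X$, which give correspondences $h(X)\{1\}\to h(V)\to h(X)\{1\}$. By transversality the composite is the identity. So $h(X)$ is $\cC_{\rm aff}$-split.
\end{proof}

\begin{sbcor}
Assume \Dz, in any characteristic. Then Beauville's conjecture {\rm\cite{Bv}} holds for every abelian variety $X$ over $k$: the group $\CH^r_{(j)}(X)$ vanishes for $j<0$ and injects into cohomology for $j=0$.
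\end{sbcor}

\begin{proof}
This group is $\Hom(\Q,h^{2r-j}(r)[j])$, and $h^{2r-j}\in\cC_{\rm aff}$.
\end{proof}

\end{document}
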